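\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{a4wide}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{conj}{The generalized Auslander conjecture}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}

\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Rad}{Rad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SL}{SL}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\La}{\mathfrak{a}}
\newcommand{\Ln}{\mathfrak{n}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
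\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\up}{\upsilon}
\renewcommand{\phi}{\varphi}

\begin{document}

\title[Proper NIL-affine actions and the Auslander conjecture]{Entropy and growth of proper NIL-affine actions, and the Auslander conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma\subseteq\Aff(N)$ act properly discontinuously on a simply connected nilpotent Lie group $N$. We prove that the entropy of a finitely supported random walk on $\Gamma$ is at most the sum of the contraction rates of its linear part. If $\Gamma$ has no infinite solvable normal subgroup, we obtain a sharp bound for the number of elements with given singular values, and a cocompact action would have to be extremal for this bound. By analysing the extremal case we show that an affine crystallographic group containing a pseudohyperbolic element has an infinite solvable normal subgroup, and that it is virtually polycyclic if its Zariski closure contains all translations. The dimension and the unipotent radical of the linear part are arbitrary.
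\end{abstract}

\maketitle

\section{Introduction}

An action is called crystallographic if it is properly discontinuous and cocompact. By Bieberbach's theorem, a crystallographic group of Euclidean isometries is virtually a lattice of translations. For affine maps, the search for a corresponding theorem has been guided by two problems.
\begin{itemize}
\item Is every affine crystallographic group virtually polycyclic (Auslander \cite{Aus})?
\item Is every torsionfree virtually polycyclic group affine crystallographic (Milnor \cite{Mil})?
\end{itemize}
The second question has a negative answer \cite{Be1}. The answer becomes positive \cite{Dek} if $\R^n$ may be replaced by a connected, simply connected nilpotent Lie group $N$, with affine group $\Aff(N)=N\rtimes\Aut(N)$. This led Burde, Dekimpe and Deschamps \cite{BDD} to the following conjecture.

\begin{conj}
Every crystallographic subgroup of $\Aff(N)$ is virtually polycyclic.
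\end{conj}

The conjecture has been treated in dimensions up to six \cite{FG,AMS3,BDD,DP,Tom}, for groups whose Zariski closure has only simple factors of real rank at most one \cite{DP,Tom}, and for affine groups with Anosov linear part \cite{Cho}. The main difficulty is that proper discontinuity alone does not force solvability \cite{Mar,AMS2}. One therefore needs to know how large a properly discontinuous group can be. Our first two theorems answer this question in all dimensions.

Let $\Ln$ be the Lie algebra of $N$, let $n=\dim N\ge1$, and let $\ell(g)\in\Aut(\Ln)$ be the linear part of $g\in\Aff(N)$. For a finitely supported probability measure $\nu$ on $\Aff(N)$, let $h(\nu)=\lim\frac1r\mathrm{Ent}(\nu^{*r})$ be its asymptotic entropy. Let $\chi_1,\dots,\chi_n$ be the Lyapunov exponents of the corresponding random products of linear parts.

\begin{thm}\label{entropy}
Let $\Gamma\subseteq\Aff(N)$ act properly discontinuously. Then every finitely supported probability measure $\nu$ on $\Gamma$ satisfies
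\[
h(\nu)\le\sum_{\chi_i<0}\abs{\chi_i}.
\]
\end{thm}

This has the form of Ruelle's inequality \cite{Rue}. The analogous bounds for general discrete linear groups, in the spirit of \cite{Led}, involve all the differences $\chi_i-\chi_j$.

Now let $\ga\in\Gamma$ act on the direct sum of the composition factors of the $\Gamma$-module $\Ln$, and let $s_1(\ga)\ge\dots\ge s_n(\ga)$ be its singular values for a fixed Euclidean norm.

\begin{thm}\label{growth}
Let $\Gamma\subseteq\Aff(N)$ act properly discontinuously and have no infinite solvable normal subgroup. Then there is a constant $C$ such that for all $t_1,\dots,t_n>0$
\[
\#\{\ga\in\Gamma\mid t_i\le s_i(\ga)\le2t_i\text{ for all }i\}\le C\prod_{t_i<1}t_i^{-1}.
\]
\end{thm}

For a linear part that is Zariski dense in $\SO(k+1,k)$, the bound is $Ct_1t_2\cdots t_k$, whereas discreteness only gives $Ct_1^{2k-1}t_2^{2k-3}\cdots t_k$. The bound is attained by Drumm's proper actions on $\R^3$ whose linear part is a lattice in $\SO(2,1)$ \cite{Dru}.

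Put $p(\ga)=\prod_i\min(1,s_i(\ga))$. Theorem \ref{growth} shows that $\sum p(\ga)$ converges once its terms are divided by a suitable power of $1+\max_i\abs{\log s_i(\ga)}$. On the other hand, $\sum p(\ga)$ diverges for every crystallographic group (Proposition \ref{div}). So a crystallographic group as in Theorem \ref{growth} would lie exactly on the borderline. We exclude the borderline for a class of affine groups of arbitrary dimension. Slightly extending the terminology of \cite{AMS2,BDD}, we call $g$ \emph{pseudohyperbolic} if $\ell(g)$ has at most one eigenvalue of modulus $1$, counted with multiplicity. A map without fixed points always has the eigenvalue $1$, so this is the least degenerate behaviour possible.

\begin{thm}\label{main}
Let $\Gamma\subseteq\Aff(\R^n)$ be a crystallographic group containing a pseudohyperbolic element.
\begin{itemize}
\item[(a)] $\Gamma$ has an infinite solvable normal subgroup.
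\item[(b)] If the Zariski closure of $\Gamma$ contains all translations, then $\Gamma$ is virtually polycyclic.
\end{itemize}
\end{thm}

Generic elements of $\SO(k+1,k)$ are pseudohyperbolic. So are those of $\SO(2,1)\times\SL_3(\R)$, the hardest case in \cite{AMS3}, and the property is not affected by adding a unipotent radical to the linear part. By (a) and \cite{CM}, the corresponding closed affine manifolds have simplicial volume zero. We do not prove the Auslander conjecture in general. The two remaining obstacles for this method are described at the end of the paper.

Some of the tools are borrowed. Putting products in general position with the help of a fixed finite set is due to Abels, Margulis and Soifer \cite{AMS1}. The limit cone is due to Benoist \cite{Be2}, and the counting of generic products to Quint \cite{Qui}. The perturbation of a critical weight in Lemma \ref{conn} is in the spirit of Patterson \cite{Pat}. The affine subspaces followed in Section \ref{key} are versions of the subspaces $E_g^+$ of \cite{AMS2,BDD}.

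\section{The entropy of properly discontinuous subgroups of $\Aff(N)$}

In this section we bring long products into diagonal form and count them by comparing volumes.

Let $\Gamma\subseteq\Aff(N)$ act properly discontinuously. Let $G$ be its Zariski closure and $U$ the unipotent radical of $G$. After a conjugation we have $G=U\rtimes L$ with $L\subseteq\Aut(N)$ reductive. The projection $\pi\colon G\to L$ is the semisimplification of $\ell$. We identify $N$ with $\Ln$ by the exponential map, so that Haar measure is Lebesgue measure, and we choose a Euclidean norm for which $L$ is closed under transposition.

Let $L=KAP_u$ be an Iwasawa decomposition, with $K$ orthogonal, $A=\exp\La$ symmetric and $P_u$ unipotent. Put $P=AP_u$ and $Q=P_uU$. Then $Q$ is a unipotent group normalized by $A$, and $G=KAQ$. If $\omega_1,\dots,\omega_n$ are the weights of $\La$ on $\Ln$, we put
\[
\rho(\la)=\sum_{i=1}^n\max(0,-\omega_i(\la)),\qquad\la\in\La.
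\]
We give $\La$ a Weyl invariant norm. For $g\in G$, let $\norm{g}$ be the larger of the operator norms of $g$ and $g^{-1}$ in a fixed faithful algebraic representation.

\begin{defi}
Fix a compact set $E\subseteq AQ$, a vector $\la\in\La$ and numbers $\kappa>0$, $M\ge0$. A product $b_r\cdots b_1$ of elements $b_i\in E\cap Qe^{\la_i}$ is \emph{controlled} by these data if
\[
\norm{\la_1+\dots+\la_i-i\la}\le M+\kappa i\qquad(1\le i\le r).
\]
\end{defi}

In the next two statements $C$ may depend on $E,\la,\kappa,M$, but not on $r$. The constants $c_G$ depend only on $G$ and the choices above. This distinction is essential.

\begin{lem}\label{diag}
Every controlled product can be written as $b_r\cdots b_1=x\,e^{\la_1+\dots+\la_r}\,y$ with $x,y\in Q$, where $\norm{y}\le C$ and $\norm{x}\le Ce^{c_G\kappa r}$.
\end{lem}

\begin{proof}
Choose an $A$-invariant central series $Q=Q_0\supset\dots\supset Q_q=1$ with one-dimensional quotients. By induction on $l$ we find $x_0,\dots,x_r\in Q$ with
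\[
x_i^{-1}b_ix_{i-1}=z_ie^{\la_i},\qquad z_i\in Q_l,\qquad\norm{x_i}\le Ce^{c_G\kappa i}.
\]
For $l=0$ take $x_i=1$. For $l=q$ we obtain the lemma, with $x=x_r$ and $y=x_0^{-1}$.

For the induction step, let $X$ be a vector of weight $\omega$ that spans the Lie algebra of $Q_l$ modulo that of $Q_{l+1}$. Write $z_i\in\exp(\zeta_iX)Q_{l+1}$. Since $\zeta_i$ is a polynomial function of $z_i$, we have $\abs{\zeta_i}\le Ce^{\theta i}$ with $\theta=c_G\kappa>0$. After enlarging $c_G$, the numbers $\sigma_i=\omega(\la_1+\dots+\la_i)$ satisfy $\abs{\sigma_i-i\omega(\la)}\le C+\theta i$. Replacing $x_i$ by $x_i\exp(t_iX)$ moves all $z_i$ into $Q_{l+1}$, provided that
\[
t_i=e^{\omega(\la_i)}t_{i-1}+\zeta_i.
\]
We solve this recursion by
\[
t_i=\sum_{1\le j\le i}e^{\sigma_i-\sigma_j}\zeta_j\quad\text{if }\omega(\la)\le4\theta,\qquad
t_i=-\sum_{i<j\le r}e^{\sigma_i-\sigma_j}\zeta_j\quad\text{if }\omega(\la)>4\theta.
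\]
In both cases the $j$-th term has absolute value at most $Ce^{5\theta i-2\theta j}$. Hence $\abs{t_i}\le Ce^{5\theta i}$, and the new $x_i$ satisfy a bound of the required form.
\end{proof}

\begin{prop}\label{count}
At most $Ce^{(\rho(\la)+c_G\kappa)r}$ elements of $\Gamma$ have the form $kb_r\cdots b_1k'$ with $k,k'\in K$ and a controlled product $b_r\cdots b_1$.
\end{prop}

\begin{proof}
Write such an element as $\ga=kxayk'$ with $a=e^{\la_1+\dots+\la_r}$, as in Lemma \ref{diag}. Let $B\subseteq\Ln$ be the centred unit cube for an orthonormal basis of weight vectors. Since $y$ is bounded, all the sets $(yk')^{-1}B$ lie in one compact set $Y$, independent of $r$. Then
\[
\ga Y\supseteq kx(aB\cap B).
\]
The map $kx$ preserves volume, so the right hand side has volume
\[
e^{-\rho(\la_1+\dots+\la_r)}\ge C^{-1}e^{-(\rho(\la)+c_G\kappa)r}.
\]
It lies in the ball of radius $Ce^{c_G\kappa r}$ about the origin, because $Q$ acts polynomially. By proper discontinuity, the sets $\ga Y$ with $\ga\in\Gamma$ cover each point a bounded number of times. Comparing volumes gives the claim.
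\end{proof}

\begin{proof}[Proof of Theorem \ref{entropy}]
Let $\ga_1,\ga_2,\dots$ be independent with law $\nu$. Independently, let $k_0$ be distributed according to an ergodic $\nu$-stationary measure on $K=G/AQ$. Define $k_i\in K$ and $b_i\in Qe^{\la_i}$ by $\ga_ik_{i-1}=k_ib_i$. The $b_i$ lie in a compact set $E$, and
\[
\ga_r\cdots\ga_1=k_rb_r\cdots b_1k_0^{-1}.
\]
By the ergodic theorem, $(\la_1+\dots+\la_r)/r$ converges almost surely to a constant $\la$. Thus, given $\kappa>0$, there is an $M$ such that with probability at least $1-\kappa$ all the products $b_r\cdots b_1$ are controlled. As $\kappa$ is arbitrary, Lemma \ref{diag} shows that the Lyapunov exponents are the numbers $\omega_i(\la)$. By Proposition \ref{count}, the measure $\nu^{*r}$ gives mass at least $1-\kappa$ to a set with at most $Ce^{(\rho(\la)+c_G\kappa)r}$ elements. Therefore
\[
h(\nu)\le\rho(\la)+c_G\kappa+\kappa\log\#\operatorname{supp}\nu .
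\]
Now let $\kappa\to0$.
\end{proof}

\section{The growth of properly discontinuous subgroups of $\Aff(N)$}\label{words}

In this section we prove Theorem \ref{growth}. Passing to a subgroup of finite index, we may assume that
\begin{equation}\label{standing}
G\text{ is Zariski connected and }\Gamma\cap\Rad(G)\text{ is finite},
\end{equation}
where $\Rad(G)$ is the solvable radical. By Auslander's theorem \cite[Theorem 8.24]{Rag}, the closure of the image of $\Gamma$ in $G/\Rad(G)$ has a solvable identity component. This component is normalized by a Zariski dense subgroup of a semisimple group, so it is trivial. Hence $\pi(\Gamma)$ is discrete and $\pi$ has finite kernel on $\Gamma$.

Let $\mu\colon G\to\La^+$ be the Cartan projection, defined by $\pi(g)\in Ke^{\mu(g)}K$. The numbers $e^{\omega_i(\mu(\ga))}$ are the $s_i(\ga)$, up to order. Both $\norm{\mu(gg')-\mu(g)}$ and $\norm{\mu(g'g)-\mu(g)}$ are at most $\norm{\mu(g')}$. Put
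\[
\Gamma_\la=\{\ga\in\Gamma\mid\norm{\mu(\ga)-\la}\le1\}.
\]
The functions $\Phi_i$ in the next lemma will only be needed in Section \ref{key}.

\begin{lem}\label{generic}
Let $\mathcal E$ be a finite-dimensional normed space of regular functions on $G\times G$. There are a finite set $F\subseteq\Gamma$, a compact set $P_0\subseteq P$ and a number $c>0$ with the following property. For all $\ga\in\Gamma$, $k\in K$ and $\Phi_1,\Phi_2,\Phi_3\in\mathcal E$ there are $f,f'\in F$ with
\[
\pi(\ga f)k\in Ke^{\mu(\ga)}P_0\qquad\text{and}\qquad\abs{\Phi_i(f',f)}\ge c\norm{\Phi_i}\quad(i=1,2,3).
\]
\end{lem}

\begin{proof}
We may assume that $\norm{\Phi_i}=1$. Write $\pi(\ga)=k_1e^{\mu}k_2$. Consider the conditions that $\Phi_i(f',f)\ne0$ and that $k_2\pi(f)k$ lies in the open Bruhat cell $\bar P_uZ_K(A)P$, where $\bar P_u$ is opposite to $P_u$. Each of them defines a nonempty Zariski open set, so some $(f',f)\in\Gamma\times\Gamma$ satisfies them all. They are also open conditions on $(k_2,k,\Phi_1,\Phi_2,\Phi_3)$, which ranges over a compact set. Hence finitely many pairs suffice, and we can arrange that $\abs{\Phi_i(f',f)}\ge c$ and $k_2\pi(f)k=\bar pzp$ with bounded factors $\bar p\in\bar P_u$, $z\in Z_K(A)$, $p\in P$.

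Since $\mu\in\La^+$, the element $e^\mu\bar pe^{-\mu}z$ is bounded. Write it as $k'p'$ with $k'\in K$ and $p'\in P$. Then $\pi(\ga f)k=k_1k'e^\mu(e^{-\mu}p'e^\mu)p$, and $e^{-\mu}p'e^\mu$ is bounded as well.
\end{proof}

\begin{defi}
For $w\in G$ define $k(w)\in K$ by $\pi(w)\in k(w)P$. Let $w,\ga\in\Gamma$. We say that $w'=\ga fw$ arises from $w$ by \emph{appending the letter} $\ga$ if $f\in F$ and $\pi(\ga f)k(w)\in Ke^{\mu(\ga)}P_0$.
\end{defi}

By Lemma \ref{generic}, every letter can be appended to every element. The factor in $K$ is necessarily $k(w')$.

\begin{lem}\label{append}
There is a constant $C$ such that the following holds.
\begin{itemize}
\item[(a)] If $w'$ arises from $w$ by appending $\ga_1,\dots,\ga_r$ in turn, then
\[
\norm{\mu(w'w^{-1})-\mu(\ga_1)-\dots-\mu(\ga_r)}\le Cr.
\]
\item[(b)] For given $w'$ and $\la$, there are at most $C$ pairs $(\ga,w)$ such that $\ga\in\Gamma_\la$ and $w'$ arises from $w$ by appending $\ga$.
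\end{itemize}
\end{lem}

\begin{proof}
(a) We have $\pi(w'w^{-1})\in Ke^{\mu(\ga_r)}P_0\cdots e^{\mu(\ga_1)}P_0K$. Move all exponentials to the left, using that the sets $e^{-\mu}P_0e^\mu$ with $\mu\in\La^+$ are uniformly bounded.

(b) The element $\pi(\ga)$ lies in the translate of a fixed compact set by $k(w')e^\la$. Such a translate contains a bounded number of elements of the discrete group $\pi(\Gamma)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{growth}]
The weights $\omega_i$ span $\La^*$, so it is enough to prove that
\begin{equation}\label{box}
\#\Gamma_\la\le Ce^{\rho(\la)}\qquad\text{for all }\la\in\La.
\end{equation}
Starting from $w_0=1$, append $r$ arbitrary letters of $\Gamma_\la$ to obtain $w_1,\dots,w_r$. By Lemma \ref{append}(b) this produces at least $(\#\Gamma_\la/C)^r$ different elements $w_r$. We have $w_r=k(w_r)b_r\cdots b_1$ with
\[
b_i=k(w_i)^{-1}w_iw_{i-1}^{-1}k(w_{i-1})\in Ue^{\mu(\ga_i)}P_0,
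\]
where $\ga_i$ is the $i$-th letter. These products are controlled with $M=0$ and with a constant $\kappa$ independent of $\la$. Only the compact set $E$ depends on $\la$. Apply Proposition \ref{count}, take $r$-th roots and let $r\to\infty$. This gives \eqref{box}.
\end{proof}

The opposite estimate for crystallographic groups does not need \eqref{standing}.

\begin{prop}\label{div}
If $\Gamma\subseteq\Aff(N)$ is crystallographic, then $\sum_{\ga\in\Gamma}p(\ga)=\infty$.
\end{prop}

\begin{proof}
Split $\Ln$ along its lower central series, and let $X_T$ be the set of vectors whose $i$-th component has norm at most $T^i$ for each $i$. For $T\ge1$, the set $X_T^{-1}X_T\subseteq X_{CT}$ is covered by $C\vol X_T$ Euclidean unit balls. Let $Y$ be compact with $\Gamma Y=N$. A left translate of $\ga Y\cap X_T$ lies in $\ell(\ga)(Y^{-1}Y)\cap X_T^{-1}X_T$. The set $\ell(\ga)(Y^{-1}Y)$ meets each unit ball in volume at most
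\[
C\abs{\det\ell(\ga)}\big/\max_j\norm{\textstyle\bigwedge^j\ell(\ga)}\le Cp(\ga),
\]
since passing to the diagonal blocks does not increase these norms. So the terms on the right of
\[
1\le\sum_{\ga\in\Gamma}\vol(\ga Y\cap X_T)/\vol X_T
\]
are bounded by $Cp(\ga)$, and each tends to $0$ as $T\to\infty$. By dominated convergence, $\sum p(\ga)$ cannot be finite.
\end{proof}

\section{Affine groups with one neutral direction}\label{key}

In this section we prove the estimate which excludes the borderline case. We again append letters, but now their Cartan projections may be far apart, so that Lemma \ref{append}(b) no longer identifies them. Instead we show that the letters which can lead to a given product occupy essentially disjoint parts of one affine subspace.

Let $N=V=\R^n$ with $n\ge2$, and let $\Gamma$ be properly discontinuous and satisfy \eqref{standing}. The \emph{limit cone} $\CL\subseteq\La^+$ is the set of limits of sequences $t_i\mu(\ga_i)$ with $\ga_i\in\Gamma$ and $t_i\downarrow0$. We assume that the fixed space $V^0$ of $A$ is a line, and we fix $\up\in\CL$ with $\ker\up=V^0$. The signs of the eigenvalues of $\up$ give an orthogonal decomposition
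\[
V=V^+\oplus V^0\oplus V^-,\qquad x=(x^+,x^0,x^-).
\]
Put $j=\dim V^+$ and $W=V^+\oplus V^0$. Both $V^+$ and $W$ are $P$-invariant. We let $G$ act linearly on $\tilde V=V\oplus\R$, and define
\[
\de(\la)=\min\{\omega(\la)\mid\omega\text{ is a weight of }\La\text{ on }\End(\tilde V),\ \omega(\up)>0\}.
\]
This function is concave. The weights on $\End(\tilde V)$ include all $\pm\omega_i$.

\subsection*{The neutral equation}
For $g\in G$, let $D(g)$ and $D'(g)$ be the determinants of the diagonal blocks of $\ell(g)$ belonging to $V^+$ and to $W$. Both depend only on $\pi(g)$, as one sees from an $L$-invariant splitting of a composition series of $V$. We have $D'^2=D^2$: on the open Bruhat cell of $L$, the quotient $D'/D$ is the scalar by which an element of $Z_K(A)A$ acts on $V^0$.

If $D(g)\ne0$, the graph $\{(x,y)\mid x=gy\}$ is therefore parametrized by $(x^+,y^0,y^-)$, and on it
\begin{equation}\label{neutral}
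x^0=c(g)+b_+(g)x^+\pm y^0+b_-(g)y^-
\end{equation}
with a number $c(g)$ and linear forms $b_\pm(g)$. By Cramer's rule, $Db_\pm$ is polynomial in $g$. The unipotent radical of the linear part can make the forms $b_\pm$ arbitrarily large, and we have to keep exact track of them.

Fix a compact set $\Omega=\Omega^{-1}=K\Omega K\subseteq G$ that is a neighbourhood of $1$, and put
\[
d(\ga)=\sup_{\Omega\ga\Omega}\abs{D},\qquad
\be_\pm(\ga)=\frac1{d(\ga)}\sup_{\Omega\ga\Omega}\abs{D}\,(1+\abs{b_\pm}^2)^{1/2}.
\]
Let $\mathcal E$ be spanned by the functions $(a',a)\mapsto\Phi(a'g_1ag_2)$, where $g_1,g_2\in G$ and $\Phi$ is $D^2$ or $D^2(1+\abs{b_\pm}^2)$. We use the set $F$ which Lemma \ref{generic} provides for this space. All norms on $\mathcal E$ are equivalent. So, given $\ga,w\in\Gamma$ and $g\in G$, we can choose $f,f'\in F$ such that $\ga fw$ arises from $w$ by appending $\ga$, and $\phi=f'\ga fg$ satisfies
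\begin{equation}\label{gen}
\abs{D(\phi)}\asymp d(\ga),\qquad1+\abs{b_\pm(\phi)}\asymp\be_\pm(\ga).
\end{equation}
The implied constants depend only on a compact set containing $g$.

Let $B_T\subseteq V$ be the closed ball of radius $T$ about the origin. For given $S,T\ge1$ put
\[
\CC(\ga)=B_S\cap\ell(\ga)^{-1}B_T,\qquad H(\ga)=T\be_+(\ga)+S\be_-(\ga),\qquad
\Lambda(\ga)=\frac{T^{j+1}S^{n-j}}{d(\ga)H(\ga)\vol\CC(\ga)}.
\]
To interpret $\Lambda(\ga)$, let $\phi$ satisfy \eqref{gen}. Consider the symmetric convex body
\[
\CC^*=\{y\in V\mid\abs{x^+},\abs{x^0}\le T\text{ and }\abs{y^0},\abs{y^-}\le S,\text{ where }x=\ell(\phi)y\}\supseteq\CC(\phi).
\]
The map $y\mapsto(x^+,y^0,y^-)$ has determinant $D(\phi)$. By \eqref{neutral}, the condition $\abs{x^0}\le T$ cuts out a proportion $\asymp T/H(\ga)$ of the set defined by the other three conditions. Since $\vol\CC(\phi)\asymp\vol\CC(\ga)$, we get $\vol\CC^*/\vol\CC(\phi)\asymp\Lambda(\ga)$. It follows that
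\begin{equation}\label{bodies}
\Lambda(\ga)\ge C^{-1}\qquad\text{and}\qquad\CC^*\subseteq C\Lambda(\ga)\,\CC(\phi).
\end{equation}
For the inclusion, make $\CC^*$ comparable to the unit ball by a linear map. The volume of $\CC(\phi)$ is then at most a constant times its inradius.

\begin{defi}
A convex, positively homogeneous function $\psi\colon\La\to\R$ is a \emph{majorant} if $\#\Gamma_\la\le Ce^{\psi(\la)}$ for some $C$ and all $\la$.
\end{defi}

By \eqref{box}, $\rho$ is a majorant. The main result of this section is the following.

\begin{prop}\label{keyprop}
Let $\psi$ be a majorant, $C_1\ge0$ and $\eta>0$. There is a constant $C$ such that for all $S,T,\Lambda\ge1$
\[
\sum_\ga\frac{e^{-\psi(\mu(\ga))}}{H(\ga)}\le C(ST\Lambda)^\eta,
\]
where $\ga$ runs over the elements of $\Gamma$ with $\ga B_S\cap B_T\ne\emptyset$, $\de(\mu(\ga))\ge-C_1$ and $\Lambda(\ga)\le\Lambda$.
\end{prop}

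\subsection*{Auxiliary letters}
We need letters which contract strongly and which are almost as numerous as a majorant allows.

\begin{lem}\label{conn}
Let $\psi$ be a majorant and $\ep>0$. There is a majorant $\psi'=\psi-t\de$ with $t\ge0$, and there are $\la\in\La$ with $\de(\la)$ arbitrarily large, such that $\#\Gamma_\la\ge e^{\psi'(\la)-\ep\de(\la)}$.
\end{lem}

\begin{proof}
Every majorant is nonnegative on $\CL$, and $\de(\up)>0$. So the set of $t\ge0$ for which $\psi-t\de$ is a majorant is bounded. It contains $0$. Choose $t$ in this set such that $t+\ep$ is not in it. The function $\psi'-\ep\de$ is convex, so $\#\Gamma_\la e^{-\psi'(\la)+\ep\de(\la)}\to\infty$ along some sequence. As $\#\Gamma_\la e^{-\psi'(\la)}$ is bounded, $\de(\la)\to\infty$ along it.
\end{proof}

We write $\Theta=\Gamma_\la$ for such a set, and $\de_0=\de(\la)$. From now on, constants $C_\Theta$ may depend on $\Theta$, while constants $C$ do not. None of them depends on $S,T,\Lambda$.

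Write $\tilde V=V_1\oplus\dots\oplus V_s$ as an orthogonal sum of $L$-invariant subspaces, with $V_s=\R$, such that $U$ consists of block upper unitriangular matrices. For any such matrix put
\[
\abs{v}=\max_{a<b}\norm{v_{ab}}^{1/(b-a)}.
\]
Then $\abs{vv'}\le C(\abs v+\abs{v'})$. Every $v\in U$ factors uniquely as $v=v^-v^{\ge}$ in $U$, where $\log v^-$ and $\log v^\ge$ lie in the sums of the negative and of the nonnegative eigenspaces of $\operatorname{ad}\up$. We have $\abs{v^-},\abs{v^\ge}\le C\abs v$. Indeed, this factorization exists in the full block unitriangular group, where it commutes with the dilations $v_{ab}\mapsto t^{b-a}v_{ab}$.

A \emph{frame} of $w\in\Gamma$ is an element $g=k(w)v$ with $v\in U$ and $gW=wW$ as affine subspaces. Its \emph{size} is $\abs v$. Let $e_W$ be a unit vector in $\bigwedge^{j+2}(W\oplus\R)\subseteq\bigwedge^{j+2}\tilde V$, and put
\[
u(w)=\norm{we_W}/\norm{\pi(w)e_W}\ge1.
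\]

\begin{lem}\label{frames}
There is a constant $C_2$, independent of $\ep$ and $\Theta$, with the following property. If $\de_0$ is large enough, there are a number $R_\Theta$ and a compact set $Y_\Theta\subseteq V$ such that, whenever $w'$ arises from $w$ by appending $m$ letters of $\Theta$:
\begin{itemize}
\item[(a)] If $m\ge m(w):=\lceil C_2(1+\log u(w))/\de_0\rceil$, then $w'$ has a frame of size at most $R_\Theta$.
\item[(b)] If $w$ has a frame of size at most $R_\Theta$, then $w'$ has such a frame $g$, and for some $t\in\R$ with $\abs t\le C_\Theta m$ we have
\[
g\{y\in W\mid\abs{y^+}\le e^{\de_0m/3},\ \abs{y^0-t}\le1\}\subseteq w'w^{-1}Y_\Theta.
\]
\end{itemize}
\end{lem}

\begin{proof}
First let $w'=\theta fw$ with $\theta\in\Theta$, and let $k(w)v$ be a frame of $w$. Collecting the factors in $U$, we obtain
\[
\theta fk(w)v=k(w')\,v_0\,e^{\mu(\theta)}v_1p,
\]
where $p\in P_0$, $\abs{v_0}\le C_\Theta$ and $\abs{v_1}\le C(1+\abs v)$. Hence
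\begin{equation}\label{step}
\theta fk(w)v=k(w')v'q,\qquad v'=v_0\,e^{\mu(\theta)}v_1^-e^{-\mu(\theta)},\qquad q=e^{\mu(\theta)}v_1^\ge p.
\end{equation}
As $qW=W$, the element $k(w')v'$ is a frame of $w'$. For large $\de_0$ we have
\[
\abs{v'}\le C_\Theta+Ce^{-\de_0/s}\abs v\le C_\Theta+e^{-\de_0/(2s)}\abs v
\]
and $e^{-\de_0/(2s)}\le\frac12$. Put $R_\Theta=2C_\Theta+1$, with this value of $C_\Theta$. Then size at most $R_\Theta$ is preserved, and it is reached after $m$ steps as soon as $e^{-m\de_0/(2s)}\abs v\le1$.

For (a) it remains to show that every $w$ has a frame of size at most $Cu(w)^C$. Write $w=k(w)vp$ with $v\in U$ and $p\in P$. Then $\norm{ve_W}=u(w)$. By the Chevalley--Rosenlicht theorem \cite[Theorem 3.1.4]{CG}, the orbit $Ue_W$ is closed and the map $U\to Ue_W$ has a polynomial section. So $v$ can be replaced by an element of size at most $Cu(w)^C$ without changing $ve_W$, and hence without changing $vW$.

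In (b), let $g_0$ be the given frame of $w$. Iterating \eqref{step} gives $w'w^{-1}g_0=gq_m\cdots q_1$, where the $q_i$ lie in a compact set depending on $\Theta$. On $W$ we have
\[
q_i^{-1}(y^+,y^0)=(\alpha_iy^++y^0a_i+a_i',\ y^0-t_i),
\]
with $\alpha_i,a_i,a_i',t_i$ bounded by $C_\Theta$. The linear maps $\alpha_i$ come from $AQ$. So they are triangular in a fixed basis of $V^+$, with diagonal entries at most $Ce^{-\de_0}$. After rescaling this basis, in a way that depends on $\Theta$, they all have norm at most $e^{-\de_0/3}$. Put $t=\sum t_i$, and apply $q_m^{-1},\dots,q_1^{-1}$ to a point $y$ as in (b). Just before $q_i^{-1}$ is applied, the neutral coordinate has absolute value at most $1+C_\Theta i$. The final point thus has norm at most
\[
C_\Theta\Big(e^{-\de_0m/3}\abs{y^+}+\sum_{i\ge1}(1+i)e^{-\de_0(i-1)/3}\Big)\le C_\Theta.
\]
Since $g_0$ is bounded, this proves (b).
\end{proof}

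\subsection*{Proof of Proposition \ref{keyprop}}
We may assume that $\eta\le1$, and it is enough to prove the estimate with $6\eta$ in place of $\eta$.

\medskip\noindent\emph{Step 1: symmetry.}
Let $k_0\in K$ represent the longest Weyl element, and put $\check\la=-\Ad(k_0)\la$. Then $\mu(\ga^{-1})=\mu(\ga)\check{\ }$. Replace
\[
\ga,\ \up,\ \psi,\ (S,T)\qquad\text{by}\qquad\ga^{-1},\ \check\up,\ \la\mapsto\psi(\check\la),\ (T,S).
\]
Up to conjugation by $k_0$, this exchanges $x$ with $y$ and $V^+$ with $V^-$. Equation \eqref{neutral} remains the same equation, and by Jacobi's formula for the minors of an inverse, $\abs D$ is replaced by $\abs{D'/\det\ell}=\abs{D/\det\ell}$. Hence, up to bounded factors, $\be_+$ and $\be_-$ are exchanged, $d$ and $\vol\CC$ are divided and multiplied by $\abs{\det\ell(\ga)}$ respectively, and $H$ and $\Lambda$ are unchanged.

It is therefore enough to bound the part of the sum where
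\begin{equation}\label{forward}
H(\ga)\le CT\be_+(\ga),
\end{equation}
for a fixed constant $C$. Let $\Sigma$ be the set of these $\ga$, which is finite, and let $Z$ be the sum over $\Sigma$.

\medskip\noindent\emph{Step 2: words.}
Fix $\ep>0$ with $6\ep\le\eta$ and $4nC_2\ep\le\eta$. Take $\psi'$ and $\Theta$ from Lemma \ref{conn}, where $\de_0$ is large in terms of the constants $C$ below. Put $R=e^{\de_0m/3}$, where $m$ is the least positive integer with
\begin{equation}\label{R}
R\ge C_\Theta'(1+m)ST\Lambda.
\end{equation}
Here $C_\Theta'\ge1$ is a constant that will be determined in Step 3. Then $R\le C_\Theta(ST\Lambda)^2$.

Let $w_0\in\Gamma$ have a frame of size at most $R_\Theta$. To append a \emph{block} to $w_0$ means to do the following.
\begin{itemize}
\item[(i)] Append $m$ arbitrary letters of $\Theta$. Let $w'$ be the result, and let $g$ and $t$ be as in Lemma \ref{frames}(b).
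\item[(ii)] Append an arbitrary $\ga\in\Sigma$, choosing $f,f'$ so that $\phi=f'\ga fg$ satisfies \eqref{gen}. We call $w^*=\ga fw'$ the \emph{middle element} of the block.
\item[(iii)] Append $m(w^*)$ arbitrary letters of $\Theta$.
\end{itemize}
The result again has a frame of size at most $R_\Theta$, so we can iterate, starting from $1$. All choices other than those of the letters are made by some fixed rule.

Give a letter appended in (i) or (iii) the weight $1/\#\Theta$, and a letter appended in (ii) the weight $e^{-\psi(\mu(\ga))}/H(\ga)$. The weight of a word is the product of the weights of its letters. Then the words with $r$ blocks have total weight $Z^r$.

\medskip\noindent\emph{Step 3: letters with a given middle element.}
Let $\Sigma(w^*)$ be the set of $\ga\in\Sigma$ that occur in (ii) in some block with middle element $w^*$. We claim that
\begin{equation}\label{mult}
\sum_{\ga\in\Sigma(w^*)}\frac1{H(\ga)}\le C_\Theta(1+m)^{n+1}R^\eta\,u(w^*)^{-\eta/n}.
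\end{equation}
Choose one such block for each $\ga$. As $F$ is finite, we may assume that they all use the same $f'$. Then $\phi W=f'w^*W$ does not depend on $\ga$. Since $D'(\phi)\ne0$, this subspace is the graph of an affine map $\xi\colon W\to V^-$. We measure volume on it in the coordinates $(x^+,x^0)$.

Because $\ga B_S$ meets $B_T$, there is a pair $\bar x=\phi\bar y$ with $\abs{\bar x}\le C_\Theta T$ and $\abs{\bar y}\le C_\Theta S$. By \eqref{neutral} and \eqref{gen}, it follows that $\abs{c(\phi)}\le C_\Theta H(\ga)$. The points $x=\phi y$ with $y\in W$ and $\abs{y^0-t}\le1$ form the slab
\[
\abs{x^0-b_+(\phi)x^+-c(\phi)\mp t}\le1
\]
in $\phi W$. Its width is $\asymp1/\be_+(\ga)$. By \eqref{forward}, its distance from the origin of the coordinates $(x^+,x^0)$ is at most $C_\Theta(1+m)T$. Let $T'$ be a sufficiently large constant multiple of $(1+m)T$, and let $\CT_\ga$ be the part of the slab where $\abs{x^+},\abs{x^0}\le T'$. Then
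\begin{equation}\label{trace}
\vol\CT_\ga\ge\frac{T'^j}{C_\Theta\be_+(\ga)}\ge\frac{T'^jT}{C_\Theta H(\ga)}.
\end{equation}

If $x=\phi y\in\CT_\ga$, then $y-\bar y\in C_\Theta(1+m)\CC^*$. By \eqref{bodies}, we obtain $\abs x,\abs y\le C_\Theta'(1+m)ST\Lambda$ for a suitable constant $C_\Theta'$, which is the one used in \eqref{R}. Thus $\abs x,\abs y\le R$. The two bounds serve different purposes.

The bound on $y$ and Lemma \ref{frames}(b) show that $\CT_\ga\subseteq f'\tilde\ga Y_\Theta$, where $\tilde\ga=w^*w_0^{-1}\in\Gamma$. By Lemma \ref{append}(a), $\tilde\ga$ determines $\mu(\ga)$ up to $C(1+m)$. By Lemma \ref{append}(b), it thus arises from at most $C(1+m)^n$ letters $\ga$. Proper discontinuity now implies that each point lies in at most $C_\Theta(1+m)^n$ of the sets $\CT_\ga$.

The bound on $x$ shows that all $\CT_\ga$ lie over the part of the box $\abs{x^+},\abs{x^0}\le T'$ where $\abs\xi\le R$. Since $\xi$ is affine, this part has relative volume at most $CR/(1+\norm\xi)$, where $\norm\xi$ is the norm of the coefficients of $\xi$. The Pl\"ucker coordinates of the graph of $\xi$ give
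\[
\norm{f'w^*e_W}\le C(1+\norm\xi)^n\abs{D'(f'w^*)}\le C(1+\norm\xi)^n\norm{\pi(f'w^*)e_W},
\]
so $u(w^*)\le C(1+\norm\xi)^n$. The relative volume is also at most $1$, and hence at most $C(Ru(w^*)^{-1/n})^\eta$. Together with \eqref{trace} and the bound on overlaps, this proves \eqref{mult}.

\medskip\noindent\emph{Step 4: counting the products.}
By Lemma \ref{conn}, an auxiliary letter $\theta$ has weight at most $Ce^{\ep\de_0}e^{-\psi'(\mu(\theta))}$. Since $\de(\mu(\ga))\ge-C_1$, a letter $\ga\in\Sigma$ has weight at most $Ce^{-\psi'(\mu(\ga))}/H(\ga)$. The function $\psi'$ is subadditive and Lipschitz. So by Lemma \ref{append}(a), a word with product $w$ has weight at most
\[
e^{-\psi'(\mu(w))}\prod_{\text{blocks}}\frac{(Ce^{\ep\de_0})^{m+1+m(w^*)}}{H(\ga)}.
\]
We sum this over all words with $r$ blocks and product $w$, removing one block at a time, beginning with the last. Let $m'$ be the number of letters appended in its part (iii). By Lemma \ref{append}(b), there are at most $C^{m'}$ possibilities for these letters and for $w^*$. The equation $m(w^*)=m'$ forces $\log u(w^*)\ge\de_0(m'-1)/C_2-1$. Next we sum over $\ga$ by \eqref{mult}. Finally there are at most $C^{m+1}$ possibilities for $f$, the letters in (i) and $w_0$.

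If $\de_0$ is so large that the constants $C$ contribute at most $e^{\ep\de_0}$ per letter, each block contributes a factor of at most
\[
C_\Theta(1+m)^{n+1}R^\eta\sum_{m'\ge0}e^{2\ep\de_0(m+m')}e^{-\eta\de_0m'/(nC_2)}\le C_\Theta R^{3\eta}=:Z'.
\]
Here we used $4nC_2\ep\le\eta$ and $e^{2\ep\de_0m}=R^{6\ep}\le R^\eta$. Therefore
\[
Z^r\le Z'^r\sum_we^{-\psi'(\mu(w))},
\]
where $w$ runs over the products of the words with $r$ blocks.

The set $\Sigma$ is finite and the frames $g$ are bounded. By \eqref{gen}, the maps $\xi$ in Step 3 are then bounded, and so are the numbers $m(w^*)$. Hence $\norm{\mu(w)}=O(r)$. Since $\psi'$ is a majorant, the last sum is bounded by a polynomial in $r$. Letting $r\to\infty$, we conclude that $Z\le Z'\le C_\Theta(ST\Lambda)^{6\eta}$. \qed

\section{The conjecture for groups with a pseudohyperbolic element}

We now combine the previous sections. The first result says that the translates of a compact set fill hardly more of a large ball than a neighbourhood of a hyperplane does.

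\begin{thm}\label{thin}
Let $\Gamma\subseteq\Aff(\R^n)$ be finitely generated, act properly discontinuously, and have no infinite solvable normal subgroup. If $\Gamma$ contains a pseudohyperbolic element, then for every compact set $Y$ and every $\eta>0$
\[
\vol(\Gamma Y\cap B_T)=O(T^{n-1+\eta})\qquad(T\to\infty).
\]
\end{thm}

\begin{proof}
We may assume that $\Gamma$ is infinite, so that $n\ge2$, and that $\eta<1$. Powers of a pseudohyperbolic element are pseudohyperbolic. By Selberg's lemma we may therefore assume that $\Gamma$ is torsionfree and satisfies \eqref{standing}. Then $\Gamma$ acts freely, so all its linear parts have the eigenvalue $1$. By Zariski density the same holds for the elements of $A$. Hence $0$ is one of the weights $\omega_i$.

Let $g\in\Gamma$ be pseudohyperbolic, and let $\la_0=\lim\mu(g^r)/r\in\CL$. The numbers $e^{\omega_i(\la_0)}$ are the moduli of the eigenvalues of $\ell(g)$. So the fixed space $V^0$ of $A$ is a line, and it equals $\ker\la_0$.

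By Lemma \ref{append}(a), applied to two letters, $\CL$ is a convex cone. Applied to $r$ copies of a letter $\ga$, with $r\to\infty$, the same lemma gives a point $\la\in\CL$ with $\norm{\mu(\ga)-\la}\le C$. For small $t>0$, the vector $\up=\la+t\la_0\in\CL$ has kernel $V^0$, and the associated function $\de$ satisfies $\de(\la)\ge0$. Only finitely many sign patterns of weights occur. So there are finitely many vectors $\up$ as in Section \ref{key}, and a constant $C_1$, such that each $\ga\in\Gamma$ satisfies $\de(\mu(\ga))\ge-C_1$ for one of them. Fix one such $\up$.

We claim that $V^-\ne0$. Otherwise $\rho$ vanishes on an open cone containing $\up$. Given $r$, we could then choose $\ga_0\in\Gamma$ with $\mu(\ga_0)$ so deep in this cone that $\rho(\mu(\ga_0\ga))=0$ for all $\ga$ of word length at most $r$. These Cartan projections lie in a ball of radius $Cr$. By \eqref{box}, $\Gamma$ would have polynomial growth. It would then be virtually solvable by the Tits alternative, contrary to our assumptions. Thus $j+1\le n-1$.

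Choose $S\ge1$ with $Y\subseteq B_S$, and let $\de(\mu(\ga))\ge-C_1$. Since $K\subseteq\Omega$, we have $d(\ga)\ge D(e^{\mu(\ga)})$, and hence $\abs{\det\ell(\ga)}/d(\ga)\le Ce^{-\rho(\mu(\ga))}$. It follows that
\[
\vol(\ga B_S\cap B_T)\le2^n\abs{\det\ell(\ga)}\vol\CC(\ga)\le CS^{n-j}\,T^{j+1}\frac{e^{-\rho(\mu(\ga))}}{H(\ga)\Lambda(\ga)}.
\]
By \eqref{bodies}, $\Lambda(\ga)$ is bounded below. Group the elements $\ga$ by the dyadic size of $\Lambda(\ga)$, and apply Proposition \ref{keyprop} with $\psi=\rho$. For fixed $S$ this gives
\[
\sum_\ga\vol(\ga B_S\cap B_T)\le CT^{j+1}\sum_{i\ge0}2^{-i}(2^iT)^\eta\le CT^{n-1+\eta}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
A crystallographic group is finitely generated, and $\Gamma Y=\R^n$ for some compact set $Y$. So (a) follows from Theorem \ref{thin}.

We prove (b) by induction on $n$, the case $n=0$ being trivial. We may assume that $G$ is Zariski connected. By hypothesis $U$ contains the translation group $V$. By (a), $\Gamma$ has an infinite solvable normal subgroup. The identity component of its Zariski closure lies in $\Rad(G)$, so $\Gamma\cap\Rad(G)$ is infinite.

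We claim that some element $\ga\ne1$ of $\Gamma$ centralizes $U$. Suppose first that $\Gamma\cap U=1$. Since $[G,\Rad(G)]\subseteq U$, the group $\Gamma\cap\Rad(G)$ is central in $\Gamma$, and hence in $G$. Now suppose that $\Gamma\cap U\ne1$. This group is a lattice in its Zariski closure, which is normal in $G$. The Lie algebra $\mathfrak d$ of this closure thus has a $\Q$-structure preserved by $\Ad\Gamma$. The Zariski closure of $\Ad\Gamma|_{\mathfrak d}$ is defined over $\Q$, and so is its unipotent radical $\Ad U|_{\mathfrak d}$. The fixed space of $U$ in $\mathfrak d$ is therefore nonzero and rational. It contains the logarithm of a nontrivial element of $\Gamma\cap U$, which proves the claim.

An affine map that commutes with all translations is a translation. So $\Gamma\cap V$ is a lattice in a nonzero invariant subspace $V'$. The group $\Gamma/(\Gamma\cap V)$ acts properly discontinuously and cocompactly on $V/V'$. Its image in $\Aff(V/V')$ contains a pseudohyperbolic element, and the Zariski closure of this image contains all translations. By induction the image is virtually polycyclic. The kernel of the action is finite, so $\Gamma$ is virtually polycyclic as well.
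\end{proof}

\begin{rem*}
Two things separate Theorem \ref{main} from the Auslander conjecture. First, with several neutral directions \eqref{neutral} becomes a system, in which some equations may be dominated by $b_+$ and others by $b_-$. The symmetry in Step 1 then no longer reduces the problem to \eqref{forward}. Second, the quotient by a normal unipotent subgroup that does not consist of translations carries in general only a polynomial action \cite{DP,Tom}, for which \eqref{neutral} need not be linear. This is the reason for the additional hypothesis in (b).
\end{rem*}

\end{document}
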